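\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}{Observation}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title{Great Sphere Fibrations That Are Not Topologically Hopf}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We disprove the conjecture, going back to Gluck, Warner and Yang, that every smooth fibration of a round sphere by great spheres is topologically equivalent to a Hopf fibration. We construct a real-analytic fibration of \(S^{47}\) by great \(3\)-spheres, with base \(\mathbb{HP}^{11}\), for which every continuous vector field tangent to the fibers has a zero. Such fibrations exist in infinitely many dimensions, and the number of their topological types is unbounded. Their great quadric bundles are not homotopy equivalent to the Segre variety, so Song's rigidity theorem fails, even topologically, without its holomorphicity assumption. The examples arise by varying a quaternionic structure from one orbit of \(\Sp(2)\) or \(\Sp(3)\) to another, and they are detected by powers of the stable homotopy class \(\beta_1\).
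\end{abstract}

\section{Introduction}
Let \(S(E)\) be the unit sphere of a Euclidean space \(E\). A smooth fibration \(\rho:S(E)\to B\) is called:
\begin{enumerate}
\item a \emph{great sphere fibration} if each fiber is the unit sphere of a linear subspace of \(E\).
\item \emph{topologically Hopf} if some homeomorphism of \(S(E)\) carries its fibers onto those of a Hopf fibration.
\end{enumerate}
Great sphere fibrations are closely tied to the Blaschke conjecture. At a point of a closed manifold whose injectivity radius equals its diameter, the directions leading to a given cut point form a great sphere, and the manifold is the mapping cone of the resulting fibration \cite{B78,M13}. This led Gluck, Warner and Yang \cite{GWY83} to seek a topological classification of these fibrations. The expected answer is stated as a conjecture in \cite{CGN15}.

\medskip
\noindent\textbf{Great sphere fibration conjecture.} Every great sphere fibration is topologically Hopf.
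\medskip

Apart from trivial cases, the possibilities are great circles in \(S^{2n-1}\), great \(3\)-spheres in \(S^{4n-1}\), and great \(7\)-spheres in \(S^{15}\). The conjecture holds for \(S^3\), and it was proved in \cite{GWY83} for \(3\)-spheres in \(S^7\) and \(7\)-spheres in \(S^{15}\). Great circles were studied by Yang \cite{Y90} and McKay \cite{M16}; the revised survey \cite{M13} reports flaws in the published proofs. In the quaternionic case, Sato \cite{S86} determined the homotopy type of Blaschke manifolds. A proof of the metric Blaschke conjecture has recently been announced \cite{OAI26}, but it concerns Blaschke manifolds and does not classify arbitrary great sphere fibrations.

The starting point of this paper is a theorem of Song \cite[Theorem~3.1]{S26}. To a great sphere fibration he attaches its \emph{great quadric bundle}
\[
Z:=\{[x+iy]\in\mathbb P(E^{\mathbb C}): x,y\text{ are orthonormal and }\rho(x)=\rho(y)\}.
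\]
If \(Z\) is a complex submanifold, he shows that \(\rho\) is orthogonally isomorphic to a Hopf fibration. For \(3\)-sphere fibers, \(Z\) is then the Segre variety \(\mathbb P^1\times\mathbb P^{2n-1}\). The conjecture predicts that the topological content of this rigidity survives when holomorphicity is dropped. We show that it does not.

\begin{thm}\label{main}
Let \(p\) be a prime with \(p=3\) or \(p\geq7\), and set \(n:=p(p^2-1)/2\). There is a real-analytic fibration of \(S^{4n-1}\) by great \(3\)-spheres such that:
\begin{enumerate}
\item every continuous vector field tangent to the fibers has a zero;
\item the fibration is not topologically Hopf;
\item its great quadric bundle is not homotopy equivalent to \(\mathbb P^1\times\mathbb P^{2n-1}\).
\end{enumerate}
There are at least \((p-1)/2\) such fibrations, no two of which are topologically equivalent. For \(p=3\), the base may be taken to be \(\mathbb{HP}^{11}\).
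\end{thm}

\begin{cor}
The great sphere fibration conjecture fails on \(S^{47}\) and on infinitely many other spheres. The number of topological types of great \(3\)-sphere fibrations of \(S^{4n-1}\) is unbounded as \(n\) varies.
\end{cor}

The examples come from the following source of flexibility.

\begin{obs}\label{obs}
Let a compact group \(G\) act orthogonally on \(E\), and suppose that the orbits of a subgroup \(\Delta\simeq\Sp(1)\) form a Hopf fibration. Then every conjugate of \(\Delta\) fibers each \(G\)-orbit in \(S(E)\) by great \(3\)-spheres. We may use different conjugates on different \(G\)-orbits, and no bound on the derivative of this choice is needed.
\end{obs}

We apply this to \(G=\Sp(k)\), acting on quaternionic \(k\times l\) matrices, with \(\Delta\) the group of scalar matrices. A choice of conjugates is given by a \(G\)-invariant map \(\tau\) from \(S(E)\) to a homogeneous space of \(G\). The bundle of tangent spaces to the fibers is pulled back by \(\tau\), and the difficulty is to make it nontrivial while keeping \(\tau\) invariant. We first produce an invariant map \(S(E)\to S^D\) representing \(\beta_1^k\), using the Becker--Gottlieb transfer (Theorem~\ref{inv}). We then show, by a theorem of Selick, that a suitable composite with this map is nonzero in \(\pi_{4n-2}(S^3)\). The first three cases are listed in Table~\ref{tab}.

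\begin{table}[htbp]
\centering
\begin{tabular}{c|ccc}
\(p\) & \(3\) & \(7\) & \(11\) \\ \hline
\(G\) & \(\Sp(2)\) & \(\Sp(3)\) & \(\Sp(3)\) \\
\(E\) & \(\mathbb H^{2\times6}\) & \(\mathbb H^{3\times56}\) & \(\mathbb H^{3\times220}\) \\
Invariant map & \(S^{47}\to S^{27}\) & \(S^{671}\to S^{425}\) & \(S^{2639}\to S^{1985}\)
\end{tabular}
\caption{The first examples.}\label{tab}
\end{table}

Two of the ideas have precedents. Maps of the form \(x\mapsto h(x)x\), with \(h\) taking values in the acting group, are a familiar tool for building exotic diffeomorphisms; see \cite{DMR04}. It is also classical that \(\beta_1\) is carried by free actions of compact groups: at the prime \(3\), it is represented by \(\Sp(2)\) with its invariant framing \cite{Sm74}.

We close with the limits of the result. We make no claim about great circles, and we do not know the smallest dimension of a counterexample. Nor do we decide whether our examples are fiber homotopy equivalent to the Hopf fibration, or whether their mapping cones are homeomorphic to \(\mathbb{HP}^n\).

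\section{Twisted Hopf fibrations}
In this section, we define the invariant that distinguishes our examples and make Observation~\ref{obs} precise.

\subsection{Definitions and conventions}
Let \(\dim_{\mathbb R}E=4n\), with \(n\geq2\), and fix an orientation of \(S(E)\). Let \(\rho:S(E)\to B\) be a fibration by great \(3\)-spheres. The linear spans of the fibers form the tautological bundle \(\mathcal V\to B\), of rank \(4\). The \emph{vertical bundle} \(\mathcal T:=\ker d\rho\) has rank \(3\), and
\[
\rho^*\mathcal V=\underline{\mathbb R}\oplus\mathcal T.
\]
Two fibrations are \emph{topologically equivalent} if a homeomorphism of \(S(E)\) carries the fibers of one onto the fibers of the other.

\begin{defn}
The \emph{vertical class} of \(\rho\) is the clutching class of \(\mathcal T\),
\[
c(\rho)\in\pi_{4n-2}(\SO(3))=\pi_{4n-2}(S^3).
\]
\end{defn}

This class does not depend on an orientation of \(\mathcal T\), since \(\operatorname O(3)=\SO(3)\times\{\pm1\}\). For the Hopf fibration it is zero.

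\begin{prop}\label{class}
If \(c(\rho)\neq0\), then \(\rho\) satisfies assertions 1--3 of Theorem~\ref{main}. Moreover, topologically equivalent fibrations \(\rho,\rho'\) satisfy \(c(\rho)=\pm c(\rho')\).
\end{prop}
\begin{proof}
A section of \(\mathcal T\) without zeros reduces its structure group to \(\SO(2)\). Since \(\pi_{4n-2}(\SO(2))=0\), this forces \(c(\rho)=0\). This proves assertion~1.

Suppose that a homeomorphism \(F\) carries the fibers of \(\rho\) onto the Hopf fibers in \(S(\mathbb H^n)\). For small \(\varepsilon>0\), set
\[
s(x):=F^{-1}\bigl(e^{i\varepsilon}F(x)\bigr).
\]
The map \(s\) preserves each fiber of \(\rho\) and has no fixed point. It tends uniformly to the identity as \(\varepsilon\to0\), so we may assume that \(s(x)\neq\pm x\) for all \(x\). Then \(s(x)-\langle s(x),x\rangle x\) is a section of \(\mathcal T\) without zeros. This contradiction proves assertion~2.

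The unit sphere bundle \(S(\mathcal T)\) consists of the orthonormal pairs \((x,y)\) lying in a common fiber, so it is a circle bundle over \(Z\). It is also an \(S^2\)-bundle over \(S^{4n-1}\). The connecting map of the latter bundle sends the fundamental class to the image \(\bar c\) of \(\pm c(\rho)\) under the isomorphism \(\pi_{4n-2}(\SO(3))\simeq\pi_{4n-2}(S^2)\). Hence
\[
\pi_{4n-2}(Z)\simeq\pi_{4n-2}(S^2)/\langle\bar c\rangle,
\qquad
\pi_{4n-2}(\mathbb P^1\times\mathbb P^{2n-1})\simeq\pi_{4n-2}(S^2).
\]
These finite groups have different orders, which proves assertion~3.

Finally, let \(F\) be a topological equivalence from \(\rho\) to \(\rho'\), covering \(\varphi:B\to B'\). By Hatcher's theorem \cite{H83}, the inclusion \(\operatorname O(4)\to\operatorname{Homeo}(S^3)\) is a weak homotopy equivalence. Thus \(\mathcal V\simeq\varphi^*\mathcal V'\) as vector bundles, and therefore
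\[
\underline{\mathbb R}\oplus\mathcal T\simeq\underline{\mathbb R}\oplus F^*\mathcal T'.
\]
After reflecting the trivial summand if necessary, this isomorphism preserves orientations. The inclusion \(\SO(3)\subset\SO(4)\) is injective on homotopy groups, so \(c(\rho)=\deg(F)\,c(\rho')\).
\end{proof}

It suffices to construct smooth examples, by the following lemma.

\begin{lem}\label{analytic}
For every smooth fibration \(\rho:S(E)\to B\) by great \(3\)-spheres, there is a real-analytic one with the same base and the same vertical class.
\end{lem}
\begin{proof}
Give \(B\) a compatible real-analytic structure. Approximate the map \(q\mapsto\mathcal V_q\) from \(B\) to \(\operatorname{Gr}(4,E)\), in the \(C^1\) topology, by a real-analytic map \(q\mapsto\mathcal V'_q\). Orthogonal projection and normalization identify \(S(\mathcal V)\) with \(S(\mathcal V')\). The evaluation map \(S(\mathcal V')\to S(E)\) is then \(C^1\)-close to the diffeomorphism \(S(\mathcal V)\to S(E)\), so it is a real-analytic diffeomorphism. Its inverse, followed by the projection to \(B\), is a great sphere fibration. The new vertical bundle is uniformly close to \(\mathcal T\), hence isomorphic to it.
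\end{proof}

\subsection{Twisting by an invariant map}\label{twisting}
Let \(E:=\mathbb H^{k\times l}\) be the space of quaternionic \(k\times l\) matrices, with inner product \(\operatorname{Re}\operatorname{tr}(xy^*)\), and set \(n:=kl\). The group \(G:=\Sp(k)\) acts orthogonally by left multiplication. Let \(\Delta\simeq\Sp(1)\) be the subgroup of scalar matrices. Its orbits on \(S(E)\) form the Hopf fibration over \(\mathbb{HP}^{n-1}\).

We use \(k=2\) and \(k=3\), and define a subgroup \(K\subset G\) by
\[
K:=\Delta\quad(k=2),\qquad K:=\Delta\cdot\SO(3)\simeq\Delta\times\SO(3)\quad(k=3).
\]
Here \(\SO(3)\subset\Sp(3)\) consists of real matrices, so it commutes with \(\Delta\). Let \(\pr:K\to\Delta\) be the projection, and let \(\partial:\pi_j(G/K)\to\pi_{j-1}(K)\) be the connecting map.

\begin{prop}\label{twist}
Let \(\tau:S(E)\to G/K\) be smooth, and suppose that \(\tau(gx)=\tau(x)\) for all \(g\in G\). The sets
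\[
L_x:=h\Delta h^{-1}x,\qquad\text{where }\tau(x)=hK,
\]
are the fibers of a great \(3\)-sphere fibration \(\rho_\tau\), and
\[
c(\rho_\tau)=\pm\pr_*\partial[\tau].
\]
If \(k=2\), the base of \(\rho_\tau\) is \(\mathbb{HP}^{n-1}\).
\end{prop}
\begin{proof}
The set \(L_x\) is well defined because \(K\) normalizes \(\Delta\). It is the unit sphere of the \(4\)-dimensional real subspace
\[
V_x:=\{h\,a\,h^{-1}x:a\in\mathbb H\}.
\]
If \(y\in L_x\), then \(\tau(y)=\tau(x)\) by invariance, and hence \(L_y=L_x\). Thus the sets \(L_x\) partition \(S(E)\).

Let \(\sigma:O\to G\) be a smooth local section of \(G\to G/K\). On the invariant open set \(\tau^{-1}(O)\), define
\[
\Phi(x):=\sigma(\tau(x))^{-1}x.
\]
This is a diffeomorphism of \(\tau^{-1}(O)\), with inverse \(x\mapsto\sigma(\tau(x))x\). It maps \(L_x\) onto the Hopf fiber \(\Delta\Phi(x)\). Hence the quotient \(B\) of the partition is covered by smoothly compatible copies of open subsets of \(\mathbb{HP}^{n-1}\), over which the quotient map is a smooth fiber bundle. The space \(B\) is Hausdorff, since \(x\mapsto V_x\) induces a continuous injection of \(B\) into the Grassmannian. So \(\rho_\tau\) is a great sphere fibration.

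Its vertical space at \(x\) is \(\{h\,a\,h^{-1}x:a\in\operatorname{Im}\mathbb H\}\). Therefore
\[
\mathcal T\simeq\tau^*(G\times_K\operatorname{Im}\mathbb H),
\]
where \(K\) acts on \(\operatorname{Im}\mathbb H\) through \(\pr\) and the double cover \(\Delta\to\SO(3)\). This gives the formula for \(c(\rho_\tau)\).

If \(K=\Delta\), the Hopf fiber \(\Delta h^{-1}x\) is independent of the choice of \(h\). The local identifications of \(B\) with \(\mathbb{HP}^{n-1}\) then agree on overlaps and give a global diffeomorphism.
\end{proof}

\section{Invariant maps between spheres}
Fix an odd prime \(p\). Write \(\pi_j^s\) for the \(j\)-th stable homotopy group of spheres, \emph{localized at \(p\)}, and set
\[
b:=2p^2-2p-2.
\]
We use the following classical facts \cite{T62,R86}:
\begin{itemize}
\item For \(0<j<b\), we have \(\pi_j^s=0\) unless \(j\equiv-1\pmod{2p-2}\). In particular, \(\pi^s_j=0\) for even \(j\) in this range, and \(\pi^s_{b-1}=0\).
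\item The generator \(\alpha_1\) of \(\pi^s_{2p-3}\) is detected by the Steenrod operation \(P^1\).
\item The group \(\pi_b^s\) has order \(p\), with generator \(\beta_1\).
\end{itemize}

\begin{thm}\label{inv}
Let \(2\leq k<p\), and let \(l\) be a multiple of \(p\) with \(2l\geq k(p-1)^2\). Set \(E:=\mathbb H^{k\times l}\) and \(D:=4kl-1-kb\), and suppose that \(D\geq kb+4\). Then there is a smooth \(\Sp(k)\)-invariant map
\[
f:S(E)\longrightarrow S^D
\]
whose class in \(\pi^s_{kb}\) is a unit multiple of \(\beta_1^k\).
\end{thm}

\noindent\textbf{Summary of proof.}
We first represent \(\beta_1\) by a circle-invariant class on \(\mathbb H^l\), supported near a small subspace. Placing one such class in each row gives a representative of \(\beta_1^k\) that is invariant under the maximal torus and supported on matrices of full rank. The transfer makes it invariant under \(\Sp(k)\), at the cost of a factor equal to the order of the Weyl group.

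\medskip
\noindent\textbf{Cohomotopy with compact supports.}
For a manifold \(X\), let \(\pi_c^j(X)\) denote its stable cohomotopy with compact supports, localized at \(p\). Classes pull back under proper maps, extend by zero from open subsets, and have external products. Moreover,
\[
\pi_c^{j+1}(X\times\mathbb R)=\pi_c^j(X),\qquad \pi_c^j(\mathbb R^d)=\pi^s_{d-j}.
\]
Suppose that a compact group \(\Gamma\subset\operatorname O(d)\) acts freely on an invariant open cone \(O\subset\mathbb R^d\setminus\{0\}\). Pullback followed by extension by zero gives
\[
I:\pi_c^{j+1}(O/\Gamma)\longrightarrow\pi_c^{j+1}(O)\longrightarrow\pi^s_{d-j-1}.
\]
Write \(O=O_1\times\mathbb R_{>0}\), with \(O_1\subset S^{d-1}\). A compactly supported map \(O_1/\Gamma\to S^j\) defines a class \(u\in\pi_c^{j+1}(O/\Gamma)\). It also defines a \(\Gamma\)-invariant map \(S^{d-1}\to S^j\), whose stable class is \(\pm I(u)\). The analogous statement holds for stable maps.

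\medskip
\noindent\textbf{Step 1. The circle.}
We use the classical description of \(\beta_1\) by the Adem relation \((P^1)^p=0\). Set
\[
N:=2l,\qquad m:=(p-1)^2,\qquad r:=N-m,\qquad e:=2r-(2p-3).
\]
Then \(r\geq m\) and \(r\equiv-1\pmod p\). Consider the stunted projective space \(X:=\mathbb{CP}^{N-1}/\mathbb{CP}^{r-1}\), with one cell in each dimension \(2(r+i)\), for \(0\leq i<m\).

Start with the stable map \(\alpha_1:S^{2r}\to S^e\) on the bottom cell. The obstruction to extending it over the cell of dimension \(2(r+i)\) lies in \(\pi^s_{2i+2p-4}\). Since \(b=2m+2p-4\), this degree is even, positive and less than \(b\) for \(1\leq i<m\). Thus \(\alpha_1\) extends to a \(p\)-local stable map \(u:X\to S^e\). We claim that the composite
\[
S^{2N-1}\longrightarrow\mathbb{CP}^{N-1}\longrightarrow X\xrightarrow{\ u\ }S^e
\]
generates \(\pi_b^s\).

Otherwise it is zero, and \(u\) extends over \(\mathbb{CP}^N/\mathbb{CP}^{r-1}\). The mod \(p\) cohomology of the cofiber of this extension has a generator \(\iota\) of degree \(e\), together with the suspensions \(\Sigma x^r,\ldots,\Sigma x^N\) of the powers of the hyperplane class \(x\). The class \(P^1\iota\) is a nonzero multiple of \(\Sigma x^r\), and \(P^1x^j=jx^{j+p-1}\). Hence \((P^1)^p\iota\) is a nonzero multiple of
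\[
\prod_{i=0}^{p-2}\bigl(r+i(p-1)\bigr)\cdot\Sigma x^N.
\]
The factors are congruent to \(-1,-2,\ldots,-(p-1)\) modulo \(p\), so this class is nonzero. This contradicts \((P^1)^p=0\), and proves the claim.

Now write \(\mathbb C^N=A\oplus A^\perp\), with \(\dim_{\mathbb C}A=m\). The space \(X\) is the one-point compactification of \(\mathbb{CP}^{N-1}\setminus\mathbb P(A^\perp)\), which is a vector bundle over \(\mathbb P(A)\). Extension by zero from any open disc subbundle is an isomorphism on \(\pi_c^*\). So, for every \(\varepsilon>0\), the cone
\[
O(A):=\{a+a':a\in A,\ a'\in A^\perp,\ |a'|<\varepsilon|a|\}
\]
carries a class
\begin{equation}\label{circle}
u_A\in\pi_c^{e+1}\bigl(O(A)/S^1\bigr)\quad\text{such that }I(u_A)\text{ generates }\pi_b^s.
\end{equation}

\medskip
\noindent\textbf{Step 2. The maximal torus.}
Identify each row space \(\mathbb H^l\) with \(\mathbb C^N\) by left multiplication by \(\mathbb C\). Let \(T\subset G=\Sp(k)\) be the torus of diagonal complex matrices. Its \(i\)-th circle acts on the \(i\)-th row by scalars.

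Since \(l\geq km/2\), we can choose mutually orthogonal coordinate subspaces \(A_1,\ldots,A_k\subset\mathbb H^l\) of quaternionic dimension \(m/2\). If \(\varepsilon\) is small, any vectors \(x_i\in O(A_i)\) are linearly independent over \(\mathbb H\), because their normalizations are close to an orthonormal system. Thus \(\prod_iO(A_i)\) is contained in the open cone
\[
U:=\{x\in E:\operatorname{rank}_{\mathbb H}x=k\},
\]
on which \(G\) acts freely. Note that \(k(e+1)=k(4l-b)=D+1\). The external product of the classes \eqref{circle}, extended by zero, is therefore a class
\[
u_T\in\pi_c^{D+1}(U/T)
\]
for which \(I(u_T)=\pm\prod_iI(u_{A_i})\) is a unit multiple of \(\beta_1^k\).

\medskip
\noindent\textbf{Step 3. The transfer.}
The projection \(U/T\to U/G\) is a smooth fiber bundle with structure group \(G\). Its fiber \(F:=T\backslash G\) is closed and connected, with Euler characteristic \(\chi=2^kk!\). Since \(k<p\), this number is prime to \(p\).

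We recall the properties of the Becker--Gottlieb transfer \cite{BG75} that we need. It is constructed fiberwise, so it preserves compact supports and gives a map
\[
\operatorname{tr}:\pi_c^*(U/T)\longrightarrow\pi_c^*(U/G).
\]
It commutes with pullback of the bundle along proper maps. For a product bundle, it is induced by a stable map \(S^0\to F_+\) of degree \(\chi\). As \(F\) is connected, that map is \(\chi\) times the inclusion of a point.

Let \(q_G:U\to U/G\) and \(q_T:U\to U/T\) be the quotient maps. The pullback of \(U/T\to U/G\) along \(q_G\) is the product \(U\times F\), which maps to \(U/T\) by \((x,Tg)\mapsto Tgx\). On the slice \(g=1\), this map is \(q_T\). Consequently,
\[
q_G^*\operatorname{tr}(u_T)=\chi\,q_T^*u_T.
\]
So \(u_G:=\operatorname{tr}(u_T)\in\pi_c^{D+1}(U/G)\) satisfies \(I(u_G)=\chi I(u_T)\), which is again a unit multiple of \(\beta_1^k\).

\medskip
\noindent\textbf{Step 4. An actual map.}
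Set \(U_1:=U\cap S(E)\), and regard \(u_G\) as an element of \(\pi_c^D(U_1/G)\). After multiplication by an integer prime to \(p\), it comes from an unlocalized stable class. Since
\[
\dim(U_1/G)\leq4kl-1=D+kb\leq2D-4,
\]
the Freudenthal suspension theorem represents this class by a map \(U_1/G\to S^D\) that equals the base point outside a compact set. We may take the map to be smooth. Pulling it back to \(U_1\) and extending by the base point gives \(f\).\qed

\section{Fibrations with nonzero vertical class}
We now combine Theorem~\ref{inv} with Proposition~\ref{twist}. What remains is to show that a certain composite is nonzero in the homotopy of \(S^3\).

\subsection{Detection in the homotopy groups of \texorpdfstring{\(S^3\)}{the 3-sphere}}
Let \(S^3\langle3\rangle\) be the \(3\)-connected cover of \(S^3\), and let \(S^{2p+1}\{p\}\) be the homotopy fiber of the degree \(p\) self-map of \(S^{2p+1}\). Let \(W_p\) be the homotopy fiber of the double suspension \(S^{2p-1}\to\Omega^2S^{2p+1}\). Localized at \(p\), the space \(W_p\) is \((2p^2-4)\)-connected. We use the following two theorems.

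\begin{thm}[Selick \cite{Se78,Se81}]\label{selick}
For every odd prime \(p\), there is a \(p\)-local homotopy equivalence
\[
\Omega^2S^{2p+1}\{p\}\simeq\Omega^2S^3\langle3\rangle\times W_p.
\]
\end{thm}

\begin{thm}[Toda; Lee--Ravenel \cite{LR94}]\label{powers}
For \(p=3\), we have \(\beta_1^5\neq0\). For \(p\geq7\), we have \(\beta_1^{p^2-p-1}\neq0\).
\end{thm}

For the case \(p=3\), see also \cite[Appendix~A3]{R86}. In both cases \(\beta_1^{p+2}\neq0\). Since \(p\beta_1=0\), it follows that
\begin{equation}\label{indiv}
\beta_1^{p+1}\text{ is not divisible by }p\text{ in }\pi_*^s.
\end{equation}

\begin{lem}\label{theta}
The \(p\)-primary component of \(\pi_{2p^2-2}(S^3)\) has order \(p\). Let \(\theta\) be a generator, and let \(w\in\pi_j(S^{2p^2-4})\) have stable class \(y\in\pi^s_*\). If \(\beta_1y\) is not divisible by \(p\), then
\[
\theta\circ\Sigma^2w\in\pi_{j+2}(S^3)
\]
has order exactly \(p\).
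\end{lem}
\begin{proof}
Localize at \(p\). Let \(\mathbb S/p\) be the mod \(p\) Moore spectrum, with bottom cell \(i:\mathbb S\to\mathbb S/p\). The fiber of the degree \(p\) map on the suspension spectrum of \(S^{2p+1}\) is \(\Sigma^{2p}\mathbb S/p\). The inclusion of the factor in Theorem~\ref{selick}, followed by stabilization, therefore gives a map of spaces
\[
\lambda:\Omega^2S^3\langle3\rangle\longrightarrow\Omega^2S^{2p+1}\{p\}\longrightarrow\Omega^\infty\Sigma^{2p-2}\mathbb S/p.
\]
The first map is an isomorphism on \(\pi_{2p^2-4}\), by the connectivity of \(W_p\). For the second map, the relevant homotopy groups of \(S^{2p+1}\) lie in the stems \(b\) and \(b-1\). These groups are \(p\)-locally stable, since Serre's stable range for \(S^{2p+1}\) consists of the stems less than \(2p^2-4\). By the five lemma, the second map is also an isomorphism on \(\pi_{2p^2-4}\). Thus
\[
\pi_{2p^2-2}(S^3)_{(p)}\simeq\pi_b(\mathbb S/p).
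\]
Since \(\pi^s_{b-1}=0\), the group on the right has order \(p\) and is generated by \(i_*\beta_1\).

Let \(\theta^\flat:S^{2p^2-4}\to\Omega^2S^3\langle3\rangle\) be the adjoint of \(\theta\). The adjoint of \(\theta\circ\Sigma^2w\) is \(\theta^\flat\circ w\). Precomposition with \(w\) acts on the homotopy of an infinite loop space through the stable class \(y\). Hence \(\lambda\circ\theta^\flat\circ w\) is a unit multiple of \(i_*(\beta_1y)\). The kernel of \(i_*\) is \(p\pi_*^s\), so this class is nonzero. Finally,
\[
p(\theta\circ\Sigma^2w)=(p\theta)\circ\Sigma^2w=0,
\]
because \(\Sigma^2w\) is a suspension.
\end{proof}

From now on, set \(k:=2\) if \(p=3\), and \(k:=3\) if \(p\geq7\). Let \(K\subset G\) be as in Section~\ref{twisting}.

\begin{lem}\label{lift}
There is a class \(t\in\pi_{2p^2-1}(G/K)\) such that \(\pr_*\partial t\) generates the \(p\)-primary component of \(\pi_{2p^2-2}(\Delta)\).
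\end{lem}
\begin{proof}
By exactness, we need an element of \(\pi_{2p^2-2}(K)\) that vanishes in \(G\) and projects to a generator.

Suppose that \(p=3\). The class \(\theta\) is represented by a composite \(S^{16}\to S^6\to S^3\), namely \(\pm\alpha_1\circ\beta_1\) \cite[Chapter~XIII]{T62}. Since \(\pi_6(\Sp(2))=0\), the image of \(\theta\) under \(\Delta\subset\Sp(2)\) is zero.

Suppose that \(p\geq7\). The homomorphisms
\[
\Sp(1)=\Delta\subset\Sp(3),\qquad \Sp(1)\to\SO(3)\subset\Sp(3)
\]
induce multiplication by \(3\) and by \(8\) on \(\pi_3\simeq\mathbb Z\). Indeed, the standard representation \(\mathbb C^6\) restricts to three copies of \(\mathbb C^2\) in the first case and to two copies of the adjoint representation in the second. These irreducible representations have Dynkin indices \(1\) and \(4\). Hence the map \(\phi:S^3\to K=\Delta\times\SO(3)\) of class \((8,-3)\) is null-homotopic in \(G\), and so is \(\phi\circ\theta\). Because \(S^3\) is a group, \(\pr\circ\phi\circ\theta=8\theta\), which is a generator.
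\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Recall that \(n=p(p^2-1)/2\), and set \(l:=n/k\). We first check the assumptions of Theorem~\ref{inv}.

For \(p=3\), we have \(l=6\) and \(2l\geq8=k(p-1)^2\). For \(p\geq7\), we have \(l=p(p^2-1)/6\), which is a multiple of \(p\). The inequality \(2l\geq3(p-1)^2\) is then equivalent to \(p^2-8p+9\geq0\), which holds. In both cases \(k<p\). Moreover,
\[
4n=2p^3-2p=(p+1)b+2p+2,
\]
and so
\begin{equation}\label{dim}
D=4n-1-kb=(p+1-k)b+2p+1=(2p^2-1)+(p-k)b.
\end{equation}
Since \(p+1-k\geq k\), we obtain \(D\geq kb+4\). Let \(f:S(E)\to S^D\) be the invariant map given by Theorem~\ref{inv}. The same inequality and the Freudenthal theorem show that its homotopy class is a triple suspension:
\[
[f]=\Sigma^3f_0,\qquad f_0\in\pi_{4n-4}(S^{D-3}).
\]

The class \(\beta_1\) is defined on every sphere of dimension at least \(2p^2-4\), since \(2p^2-4>b+1\). By \eqref{dim}, composing \(p-k\) copies of it gives
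\[
z_0\in\pi_{D-3}(S^{2p^2-4})\quad\text{with stable class }\beta_1^{p-k}.
\]
Let \(z:S^D\to S^{2p^2-1}\) be a smooth representative of \(\Sigma^3z_0\). For \(1\leq j\leq(p-1)/2\), let \(t_j:S^{2p^2-1}\to G/K\) be a smooth representative of \(jt\), with \(t\) as in Lemma~\ref{lift}. Define
\[
\tau_j:S(E)\xrightarrow{\ f\ }S^D\xrightarrow{\ z\ }S^{2p^2-1}\xrightarrow{\ t_j\ }G/K.
\]
This map is smooth, and it is \(G\)-invariant because \(f\) is. Proposition~\ref{twist} gives a fibration \(\rho_j:=\rho_{\tau_j}\) of \(S(E)=S^{4n-1}\) by great \(3\)-spheres.

Take \(\theta:=\pr_*\partial t\) as the generator in Lemma~\ref{theta}, and set \(w:=z_0\circ f_0\). Then \([z\circ f]=\Sigma^3w\), and therefore
\[
c(\rho_j)=\pm\pr_*\partial\bigl(jt\circ\Sigma^3w\bigr)=\pm j\,(\theta\circ\Sigma^2w).
\]
The stable class \(y\) of \(w\) is a unit multiple of \(\beta_1^{p-k}\beta_1^k=\beta_1^p\). By \eqref{indiv}, the product \(\beta_1y\) is not divisible by \(p\). Lemma~\ref{theta} shows that \(\theta\circ\Sigma^2w\) has order exactly \(p\).

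Thus the classes \(c(\rho_j)\), for \(1\leq j\leq(p-1)/2\), are nonzero and pairwise distinct up to sign. By Lemma~\ref{analytic}, we may replace each \(\rho_j\) by a real-analytic fibration with the same base and vertical class. Proposition~\ref{class} now gives assertions 1--3 and shows that the fibrations are pairwise topologically inequivalent. For \(p=3\), we have \(k=2\) and \(n=12\), so the base is \(\mathbb{HP}^{11}\) by Proposition~\ref{twist}.\qed

\end{document}
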